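# Even-dimensional space forms globally minimize the $L^p$-norm of curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the sharp constant in $\int_M|\mathrm{Rm}|^{n/2}\ge c_n|\chi(M)|$ for every even $n\ge6$, and show that equality holds exactly for metrics of constant curvature. Consequently, spherical and hyperbolic metrics in these dimensions are the unique global minimizers of $\int|\mathrm{Rm}|^p$ at fixed volume, for every $p\ge n/2$.

## 1. Known and new results

Manifolds are closed and connected, and metrics are smooth. Put
$$\mathcal R_p(g)=\int_M|\mathrm{Rm}_g|^p\,dv_g,\qquad |\mathrm{Rm}|^2=\sum R_{ijkl}^2 .$$

### Previous results

*Local results.* The source paper, Maity [M1], proves strict stability of $\mathcal R_p$ at fixed volume for spherical space forms ($p\ge2$) and hyperbolic manifolds ($p\ge n/2$). It deduces that these metrics minimize $\mathcal R_p$ in a small $C^{2,\alpha}$-neighbourhood. It also states results for products, which we discuss in Section 5.

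Gursky and Viaclovsky [GV] proved local minimality results for quadratic curvature functionals. Maity [M2] later treated rank-one symmetric spaces for certain $p$. Bhattacharya and Maity [BM] found symmetric spaces that are unstable for $\mathcal R_{n/2}$.

*Global results.* For $n=4$, the Chern–Gauss–Bonnet formula shows that Einstein metrics minimize $\mathcal R_2$ (see [B, Ch. 4]). For $n=3$, hyperbolic metrics minimize $\mathcal R_{3/2}$, because Perelman's work determines their Yamabe invariant.

In higher even dimensions, Chern–Gauss–Bonnet classically gives $\mathcal R_{n/2}\ge c_n|\chi|$ for some $c_n>0$, without identifying the best constant. The sharp volume comparison of Besson, Courtois and Gallot [BCG] requires an entropy bound or a pointwise Ricci bound.

To my knowledge, global minimality of the round or hyperbolic metric was not known in any dimension $n\ge5$. This account is from memory, as I could not search the literature.

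### New results

Let $R\in\operatorname{End}(\Lambda^2T_xM)$ be the curvature operator, normalized to be the identity on the unit sphere. Its Hilbert–Schmidt norm satisfies $|\mathrm{Rm}|=2|R|$. Define
$$\mathcal E=\{\lambda\,\Lambda^2U:\lambda\in\mathbb R,\ U\in O(n)\},\qquad 
c_n=\tfrac12\operatorname{Vol}(S^n)\,\big(2n(n-1)\big)^{n/4}.$$

**Theorem A.** *Let $n\ge6$ be even. Every closed Riemannian $n$-manifold satisfies*
$$\int_M|\mathrm{Rm}|^{n/2}\,dv\ \ge\ c_n|\chi(M)|,\tag{1}$$
*with equality if and only if the sectional curvature is constant. Moreover, there is $\delta_n>0$, depending only on $n$, such that*
$$\int_M|\mathrm{Rm}|^{n/2}\,dv-c_n|\chi(M)|\ \ge\ \delta_n\int_M|R|^{n/2-2}\operatorname{dist}(R,\mathcal E)^2\,dv.\tag{2}$$

**Theorem B.** *Let $(M,g_0)$ be a spherical space form or a hyperbolic manifold of even dimension $n\ge6$, and let $p\ge n/2$. Then **every** metric $g$ on $M$ with the same volume as $g_0$ satisfies*
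$$\mathcal R_p(g)\ge\mathcal R_p(g_0).$$
*Equality holds if and only if $g$ is isometric to $g_0$.*

Theorem B replaces the small neighbourhood in [M1] by the whole space of metrics. Inequality (2) is a stability estimate valid for all metrics. For spheres, neither the parity assumption nor the bound $p\ge n/2$ can be dropped (Section 5).

The core of the proof is a sharp pointwise bound for the Gauss–Bonnet integrand. It uses two general ideas from elsewhere: minimizing a norm along an $SL(n)$-orbit, as in Kempf–Ness theory, and positivity under partial transposition, as in Peres's separability criterion. For diagonal curvature operators the bound is a hafnian inequality, which I recall from work of Roos. It is related to the permanent inequality of Carlen, Lieb and Loss.

## 2. A product inequality for double forms

Let $V$ be a Euclidean space with orthonormal basis $e_1,\dots,e_n$, and let $\Lambda^q=\Lambda^qV$. Operators carry the Hilbert–Schmidt norm, and $*$ denotes the adjoint. Tensor products of operators are ungraded.

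Let $\varepsilon_i=e_i\wedge\cdot$, $\iota_i=\varepsilon_i^*$ and $E_{ij}=\varepsilon_i\iota_j$. Then
$$\iota_i\varepsilon_j=\delta_{ij}-E_{ji},\qquad \sum_iE_{ii}=q\ \text{ on }\Lambda^q .$$

The wedge map $w:\Lambda^a\otimes\Lambda^b\to\Lambda^{a+b}$ satisfies $ww^*=\binom{a+b}{a}$. For $R\in\operatorname{End}\Lambda^a$ and $S\in\operatorname{End}\Lambda^b$, put
$$R\wedge S=w(R\otimes S)w^*.$$
Under $\operatorname{End}\Lambda^a=\Lambda^a\otimes\Lambda^a$, this is the usual product of double forms,
$$(\alpha\otimes\alpha')\wedge(\beta\otimes\beta')=(\alpha\wedge\beta)\otimes(\alpha'\wedge\beta').$$
It is associative and commutative.

Call $R\in\operatorname{End}\Lambda^2$ **balanced** if
$$\operatorname{tr}(E_{ij}RR^*)=\operatorname{tr}(E_{ij}R^*R)=\tfrac2n\,\delta_{ij}|R|^2\qquad\text{for all }i,j.$$

**Proposition 1.** *Let $2\le q\le n-2$. If $R\in\operatorname{End}\Lambda^2$ is balanced and $S\in\operatorname{End}\Lambda^q$ is arbitrary, then*
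$$|R\wedge S|^2\le\frac{\binom{q+2}2\binom{n-q}2}{\binom n2}\,|R|^2|S|^2.\tag{3}$$
*Equality holds when $R$ and $S$ are identity operators.*

**Proof.** Put $r=n-q\ge2$, $N=\binom{q+2}2$ and $\mathcal H=\Lambda^2\otimes\Lambda^q$. For identity operators, (3) is the equality $N^2\binom n{q+2}=N\binom r2\binom nq$. In general, normalize so that $|R|=|S|=1$.

*Step 1: three operators on $\mathcal H$.* For a pair $J=\{i<j\}$, write $e_J=e_i\wedge e_j$, $\varepsilon_J=\varepsilon_i\varepsilon_j$ and $\iota_J=\varepsilon_J^*$. Put $E_{JK}=\varepsilon_J\iota_K$. On $\Lambda^2$ these are the matrix units. Define symmetric operators
$$C=\sum_{i,j}E_{ij}\otimes E_{ji},\qquad D=\sum_{J,K}E_{JK}\otimes E_{KJ},\qquad W=w^*w=\sum_{J,K}E_{JK}\otimes\iota_J\varepsilon_K .$$
The anticommutation relations give
$$\iota_j\iota_i\varepsilon_k\varepsilon_l=(\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk})-(\delta_{ik}E_{lj}-\delta_{jk}E_{li}-\delta_{il}E_{kj}+\delta_{jl}E_{ki})+\varepsilon_k\varepsilon_l\iota_j\iota_i .$$
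Equivalently, $\iota_J\varepsilon_K=\delta_{JK}-\sum_{a,b}\langle e_J,E_{ab}e_K\rangle E_{ba}+E_{KJ}$. Hence
$$W=1-C+D.\tag{4}$$

*Step 2: positive operators.* We claim that
$$W\ge0,\qquad 1-\frac WN\ge0,\qquad Y:=2-C-\frac4{q+2}W\ge0.\tag{5}$$
The first two follow from $W=w^*w$ and $ww^*=N$.

For the third, let $G=\sum_j\iota_j\otimes\varepsilon_j:\mathcal H\to\Lambda^1\otimes\Lambda^{q+1}$, and let $w_1$ be the wedge map on the target. Then
$$G^*G=\sum_{i,j}E_{ij}\otimes(\delta_{ij}-E_{ji})=2-C,\qquad w_1G=-2w,\qquad w_1w_1^*=q+2.$$
Therefore $4W=G^*w_1^*w_1G\le(q+2)(2-C)$.

*Step 3: operators with positive partial transpose.* Define a linear map $\Gamma$ on $\operatorname{End}\mathcal H$ by $(A_1\otimes A_2)^\Gamma=A_1^*\otimes A_2$. Let $L=\sum_j\varepsilon_j\otimes\varepsilon_j$. On $\Lambda^a\otimes\Lambda^b$,
$$L^*L=\sum_{i,j}(\delta_{ij}-E_{ji})\otimes(\delta_{ij}-E_{ji})=LL^*+n-a-b.\tag{6}$$
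Let $X$ be the operator $LL^*$ on $\mathcal H$. Since $L^2=2\sum_J\varepsilon_J\otimes\varepsilon_J$, equation (6) on $\Lambda^1\otimes\Lambda^{q-1}$ gives
$$C^\Gamma=X,\qquad D^\Gamma=\tfrac14L^2(L^*)^2=\tfrac14X(X-r).$$

On $\Lambda^0\otimes\Lambda^{q-2}$ we have $L^*L=r+2$. So on $\Lambda^1\otimes\Lambda^{q-1}$ the spectrum of $LL^*$ lies in $\{0,r+2\}$, and that of $L^*L$ lies in $\{r,2r+2\}$. Thus
$$\operatorname{spec}X\subset\{0,\ r,\ 2r+2\}.$$

Now put
$$Q=(r-2)C+4-4W,\qquad Z=W+r-1.$$
By (4), $Q^\Gamma=X(2r+2-X)$ and $Z^\Gamma=\frac14(X-r)(X-4)$. Their eigenvalues are:

| $X$ | $0$ | $r$ | $2r+2$ |
|---|---|---|---|
| $Q^\Gamma$ | $0$ | $r(r+2)$ | $0$ |
| $Z^\Gamma$ | $r$ | $0$ | $(r-1)(r+2)/2$ |

In particular,
$$Q^\Gamma\ge0,\qquad Z^\Gamma\ge0,\qquad \operatorname{im}Q^\Gamma=\ker Z^\Gamma=\ker(X-r).\tag{7}$$

*Step 4: a bilinear form.* Let $T=R\otimes S$. For $A,B\in\operatorname{End}\mathcal H$, define
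$$b(A,B)=\tfrac12\big(\operatorname{tr}(ATBT^*)+\operatorname{tr}(BTAT^*)\big).$$
If $A,B\ge0$, then $\operatorname{tr}(ATBT^*)=|A^{1/2}TB^{1/2}|^2$. In that case $b(A,B)\ge0$, and $b(A,B)=0$ forces $ATB=BTA=0$.

Also,
$$b(A^\Gamma,B^\Gamma)=b(A,B).\tag{8}$$
By bilinearity, it suffices to check this for $A=A_1\otimes A_2$ and $B=B_1\otimes B_2$. The traces then factor, and $\operatorname{tr}(A_1RB_1R^*)=\operatorname{tr}(A_1^*RB_1^*R^*)$.

We have $b(1,1)=1$. Because $R$ is balanced,
$$\operatorname{tr}(CTT^*)=\sum_{i,j}\operatorname{tr}(E_{ij}RR^*)\operatorname{tr}(E_{ji}SS^*)=\frac{2q}n.$$
The same holds with $T^*T$ in place of $TT^*$, so $b(C,1)=2q/n$.

*Step 5: conclusion.* Write
$$x=b(W,W)=|wTw^*|^2=|R\wedge S|^2,\qquad y=b(C,W),\qquad z=b(1,W).$$
By (5), (7) and (8), the following three quantities are nonnegative:
$$\begin{aligned}
b(Q,Z)&=(r-2)y-4(r-2)z-4x+\frac{2r(r-1)(q+2)}n,\\
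b(Y,W)&=2z-y-\frac{4x}{q+2},\\
b(1-W/N,W)&=z-\frac{2x}{(q+1)(q+2)}.
\end{aligned}$$
In the first line we used $2q(r-2)+4n=2r(q+2)$. Add the three lines with weights $1$, $r-2$ and $2(r-2)$. The terms in $y$ and $z$ cancel, leaving
$$b(Q,Z)+(r-2)\,b(Y,W)+2(r-2)\,b(1-W/N,W)=\frac{2r(r-1)(q+2)}n-\frac{4(n-1)}{q+1}\,x.\tag{9}$$
The left side is nonnegative, so
$$x\le\frac{(q+1)(q+2)\,r(r-1)}{2n(n-1)}.$$
This is (3). ∎

Let $I$ denote the identity of $\Lambda^2$. For $A\in\operatorname{End}V$, define $\rho(A)\in\operatorname{End}\Lambda^2$ by
$$\rho(A)(u\wedge v)=Au\wedge v+u\wedge Av.$$
Under our identifications, $\rho(A)=\sum A_{ij}E_{ij}=L(A)$, and $L^*A=\operatorname{tr}A$. Thus (6) gives
$$\langle\rho(A),\rho(B)\rangle=(n-2)\langle A,B\rangle+\operatorname{tr}A\operatorname{tr}B.\tag{10}$$

**Lemma 2.** *Let $n\ge5$ and let $R$ be balanced. If equality holds in (3) for $q=2$ and $S=R$, then $R\in\mathcal E$.*

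**Proof.** Assume $|R|=1$. Since $r=n-2>2$, all three values of $b$ in (9) vanish.

*First, $R$ is a multiple of an orthogonal operator.* The vanishing of the third value gives
$$z=\frac x6=\frac{(n-2)(n-3)}{n(n-1)}.$$
For $q=2$, the operator $D$ interchanges the two factors of $\mathcal H$. So (4) gives $z=1-\frac4n+\operatorname{tr}\big((RR^*)^2\big)$. Hence $\operatorname{tr}\big((RR^*)^2\big)=1/\binom n2$, while $\operatorname{tr}(RR^*)=1$. By the equality case of Cauchy–Schwarz, $RR^*$ is scalar. Thus $R$ is a multiple of an orthogonal operator $O$.

*Second, conjugation by $O$ preserves $\rho(\operatorname{End}V)$.* From $b(Q,Z)=0$ and (8) we get $Z^\Gamma TQ^\Gamma=0$. By (7), $T$ preserves $\ker(X-r)$. By (6), this space is $\{\rho(A):\operatorname{tr}A=0\}$. On $\mathcal H=\operatorname{End}\Lambda^2$, the operator $T$ acts by $B\mapsto RBR^*$. Since $\rho(1)=2I$, the claim follows.

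*Third, we identify $O$.* For a unit vector $v$, the operator $\Pi_v=\rho(vv^*)$ is the orthogonal projection onto $v\wedge V$, of rank $n-1$. Write $O\Pi_vO^*=\rho(A)$. We may take $A$ symmetric, with eigenvalues $a_i$.

All sums $a_i+a_j$ with $i<j$ lie in $\{0,1\}$, and both values occur. Three distinct eigenvalues would give three distinct sums, as would two distinct eigenvalues that are both repeated. So the spectrum of $A$ is
$$(1,0,\dots,0)\quad\text{or}\quad(-\tfrac12,\tfrac12,\dots,\tfrac12).$$
The second gives rank $\binom{n-1}2\ne n-1$. Therefore $O\Pi_vO^*=\Pi_{v'}$ for some unit vector $v'$. By (10), $\langle u',v'\rangle^2=\langle u,v\rangle^2$ for all unit vectors $u,v$.

In particular, the vectors $u_i=e_i'$ are orthonormal. Since $O(e_i\wedge e_j)$ lies in both $u_i\wedge V$ and $u_j\wedge V$,
$$O(e_i\wedge e_j)=s_{ij}\,u_i\wedge u_j,\qquad s_{ij}=s_{ji}=\pm1.$$
Take $v=n^{-1/2}\sum e_i$. After changing the signs of some $u_i$, we have $v'=n^{-1/2}\sum u_i$. The equation $v'\wedge O(v\wedge e_j)=0$ then gives $s_{ij}=s_{lj}$ for distinct $i,j,l$. So all the $s_{ij}$ agree, and $O=\pm\Lambda^2U$, where $Ue_i=u_i$. ∎

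## 3. The sharp bound for the Gauss–Bonnet integrand

Let $n=2k$. Since $\operatorname{End}\Lambda^n$ is one-dimensional, we can define a polynomial $P$ on $\operatorname{End}\Lambda^2$ by
$$R^{\wedge k}=P(R)\,I^{\wedge k}.$$
In components,
$$P(R)=\frac1{2^k\,n!}\sum_{\sigma,\tau\in S_n}\operatorname{sgn}(\sigma\tau)\prod_{i=1}^kR_{\sigma(2i-1)\sigma(2i)\tau(2i-1)\tau(2i)}.$$
This is the Gauss–Bonnet integrand, normalized by $P(I)=1$. The definition gives
$$P(\Lambda^2A\circ R)=P(R\circ\Lambda^2A)=\det A\cdot P(R)\qquad(A\in\operatorname{End}V).\tag{11}$$

**Theorem 3.** *Let $n=2k\ge6$. For every $R\in\operatorname{End}\Lambda^2$,*
$$\Delta(R):=\Big(\frac{|R|}{|I|}\Big)^k-|P(R)|\ \ge\ 0,$$
*with equality if and only if $R\in\mathcal E$. Moreover, for some $\delta_n'>0$,*
$$\Delta(R)\ge\delta_n'\,|R|^{k-2}\operatorname{dist}(R,\mathcal E)^2.\tag{12}$$

**Proof.** *The inequality.* Let $R$ maximize $|P|$ on the sphere $|R|=|I|$. The maximum is at least $P(I)=1$.

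We first show that $R$ is balanced. If $\operatorname{tr}A=0$, then $P(\Lambda^2e^{tA}\circ R)=P(R)$ by (11). Maximality and homogeneity force $|\Lambda^2e^{tA}\circ R|\ge|R|$ for all $t$. Differentiating at $t=0$ gives $\operatorname{tr}(\rho(A)RR^*)=0$. Composing on the right instead gives $\operatorname{tr}(\rho(A)R^*R)=0$. Since $\rho(1)=2I$, these identities say that $R$ is balanced.

Proposition 1 now gives
$$|R^{\wedge(j+1)}|^2\le\binom{2j+2}2\binom{n-2j}2|R^{\wedge j}|^2,\qquad j=1,\dots,k-1.\tag{13}$$
Each of these is an equality when $R$ is replaced by $I$. Hence $|R^{\wedge k}|\le|I^{\wedge k}|$, so the maximum of $|P|$ is exactly $1$. This proves $\Delta\ge0$.

*Equality.* A nonzero $R$ with $\Delta(R)=0$ is, after scaling, a maximizer. It is therefore balanced, and every inequality in (13) is an equality. The case $j=1$ and Lemma 2 give $R\in\mathcal E$. Conversely, $\Delta$ vanishes on $\mathcal E$ by (11).

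*The estimate (12).* Both sides are multiplied by $|\lambda|^k$ under $R\mapsto\lambda\,\Lambda^2U\circ R$, for $U\in O(n)$. By compactness and the equality case, it suffices to treat $R$ for which $\operatorname{dist}(R,\mathcal E)/|R|$ is small. By the symmetry just noted, we may assume that a nearest point of $\mathcal E$ is $I$.

Then $R=I+H$, where $|H|=\operatorname{dist}(R,\mathcal E)$ is small. Also $H$ is orthogonal to $I$ and to $\rho(A)$ for every skew-symmetric $A$. Thus $\operatorname{tr}H=0$, and $h_{ij}=\operatorname{tr}(E_{ij}H)$ is symmetric. By (4),
$$\operatorname{tr}(H\wedge H)=\operatorname{tr}\big(W(H\otimes H)\big)=-\sum h_{ij}^2+\operatorname{tr}(H^2)\le|H|^2.$$
For $B\in\operatorname{End}\Lambda^{2j}$, the product $I^{\wedge(k-j)}\wedge B$ is a fixed multiple of $\operatorname{tr}B$. Since $\operatorname{tr}(I\wedge I)=6\binom n4$, we get
$$0<P(I+H)=1+\binom k2\frac{\operatorname{tr}(H\wedge H)}{6\binom n4}+O(|H|^3)\le1+\frac{|H|^2}{2(n-1)(n-3)}+O(|H|^3).$$
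On the other hand,
$$\Big(\frac{|I+H|}{|I|}\Big)^k=1+\frac{|H|^2}{2(n-1)}+O(|H|^4).$$
Therefore
$$\Delta(I+H)\ge\frac{n-4}{2(n-1)(n-3)}|H|^2-O(|H|^3),$$
which proves (12). ∎

## 4. Proofs of Theorems A and B

The cone $\mathcal E$ contains curvature tensors of nonconstant sectional curvature, such as $\Lambda^2U$ for a reflection $U$. The equality case of Theorem A therefore needs a geometric argument.

**Proposition 4.** *Let $(M,g)$ be closed and connected, of dimension $n\ge4$. If $R\in\mathcal E$ at every point, then $g$ has constant sectional curvature.*

**Proof.** Suppose $g$ is not flat. Put $\mu=(|R|/|I|)^{1/2}$, and let $\Omega$ be a component of $\{\mu>0\}$. The function $\mu$ is continuous on $M$ and smooth on $\Omega$. On $\Omega$,
$$R=\sigma\mu^2\Lambda^2U,\qquad\sigma=\pm1,\quad U\text{ orthogonal}.$$

*Step 1: $U$ is locally a smooth symmetric involution.* An orthogonal map that preserves every $2$-plane is $\pm1$. So the homomorphism $(\sigma,U)\mapsto\sigma\Lambda^2U$ has kernel $\{(1,\pm1)\}$, and it is a double covering of a closed Lie subgroup of $O(\Lambda^2)$. Hence $\sigma$ is constant on $\Omega$, and $U$ is unique up to sign and can locally be chosen smoothly.

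Symmetry of $R$ gives $\Lambda^2(U^2)=I$, so $U^2=\pm1$. If $U^2=-1$, choose orthonormal vectors with $Ue_1=e_2$ and $Ue_3=e_4$. Then
$$R_{1234}+R_{2314}+R_{3124}=-2\sigma\mu^2\neq0,$$
contradicting the first Bianchi identity. So $U^2=1$. Let $V_\pm$ be the $\pm1$-eigenbundles of $U$.

*Step 2: $A=\mu U$ is a Codazzi tensor.* This is the classical observation of T. Y. Thomas that the Gauss equation implies the Codazzi equation in rank at least four. We include the proof.

At a point, put $\theta_v=\langle A\,\cdot,v\rangle$ and $\tau_v=\langle d^\nabla A(\cdot,\cdot),v\rangle$. Since $R=\sigma\Lambda^2A$, the second Bianchi identity says
$$\tau_v\wedge\theta_u=\tau_u\wedge\theta_v\qquad\text{for all }u,v.$$
Wedging with $\theta_v$ gives $\tau_v\wedge\theta_v\wedge\theta_u=0$. The $\theta_u$ exhaust the $1$-forms and $n\ge4$, so $\tau_v\wedge\theta_v=0$. Polarizing gives $\tau_v\wedge\theta_u=-\tau_u\wedge\theta_v$. Hence $\tau_v\wedge\theta_u=0$ for all $u$, and so $\tau_v=0$.

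Thus $B(X,Y,Z)=\langle(\nabla_XA)Y,Z\rangle$ is totally symmetric. Since $\nabla_XU$ anticommutes with $U$,
$$B(X,Y,Z)=\pm(X\mu)\langle Y,Z\rangle\qquad\text{for }Y,Z\in V_\pm.\tag{14}$$
Take orthonormal $X,Y$ in the same eigenspace, and compare $B(X,Y,Y)$ with $B(Y,X,Y)$. This shows that $d\mu$ vanishes on each eigenspace of dimension at least two.

*Step 3: the case where neither eigenspace has dimension one.* Here $\mu$ is constant on $\Omega$, so $\Omega=M$. Among any three eigenvectors, two lie in the same eigenspace. So (14) gives $B=0$, and $V_\pm$ are parallel.

If both were nonzero, mixed planes would have curvature zero. Their curvature is $-\sigma\mu^2\ne0$. Hence $U=\pm1$, and $g$ has constant curvature.

*Step 4: an eigenspace of dimension one is impossible.* Choose the sign of $U$ so that $V_-$ is a line, locally spanned by a unit field $\xi$. Then $d\mu$ vanishes on $\xi^\perp$. Since $U=1-2\xi\xi^*$,
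$$B(X,\xi,Y)=-2\mu\langle\nabla_X\xi,Y\rangle\qquad\text{for }Y\perp\xi.$$
Symmetry of $B$ and (14) give
$$\nabla_\xi\xi=0,\qquad\nabla_X\xi=hX\ \ (X\perp\xi),\qquad h=-\frac{\xi\mu}{2\mu}.$$
The integral curves of $\xi$ are therefore geodesics. Planes containing $\xi$ have curvature $-\sigma\mu^2$, so the Riccati equation along these geodesics is $h'+h^2=\sigma\mu^2$. For $y=1/\mu$ we have $y'=2hy$, and the equation becomes
$$2yy''=(y')^2+4\sigma.\tag{15}$$
Differentiating gives $y'''=0$. So $y$ is a polynomial of degree at most two, and it is nonconstant by (15).

Let $\gamma:\mathbb R\to M$ be the geodesic starting at any point of $\Omega$ in the direction $\xi$. It stays tangent to $V_-$ while it remains in $\Omega$. It cannot leave $\Omega$ in finite time, since the polynomial $y=1/\mu$ would then blow up. Hence $y$ is positive on all of $\mathbb R$, and
$$y=a(t-t_0)^2+b,\qquad a,b>0.$$
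Equation (15) forces $\sigma=1$ and $ab=1$. Consequently
$$\frac{|y'|}{y}\le\sqrt{a/b}=\frac1b=\mu(\gamma(t_0))\le\max_M\mu.$$

The starting point was arbitrary, so $|d\log\mu|\le\max_M\mu$ throughout $\Omega$. Thus $\mu$ cannot tend to zero along a path of finite length in $\Omega$, and so $\Omega=M$. By compactness, $1/\mu$ is then bounded. This contradicts the unboundedness of $y$. ∎

**Proof of Theorem A.** The Chern–Gauss–Bonnet theorem [C] states that
$$\int_MP(R)\,dv=\tfrac12\operatorname{Vol}(S^n)\,\chi(M).$$
For nonorientable $M$ it follows by passing to the orientation cover. Since $|\mathrm{Rm}|^2=2n(n-1)\,|R|^2/|I|^2$,
$$\mathcal R_{n/2}(g)=\big(2n(n-1)\big)^{n/4}\int_M\big(|P(R)|+\Delta(R)\big)\,dv\ \ge\ c_n|\chi(M)|+\big(2n(n-1)\big)^{n/4}\int_M\Delta(R)\,dv.$$
Theorem 3 now gives (1) and (2).

If equality holds in (1), then $R\in\mathcal E$ everywhere, and Proposition 4 shows that the curvature is constant. Conversely, if $R=cI$ with $c$ constant, then $\Delta(R)=0$ and $P(R)=c^{n/2}$ is constant, so equality holds. ∎

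**Proof of Theorem B.** Scale both volumes to $1$. By Hölder's inequality and Theorem A,
$$\mathcal R_p(g)\ge\mathcal R_{n/2}(g)^{2p/n}\ge\big(c_n|\chi(M)|\big)^{2p/n}=\mathcal R_p(g_0).$$

If equality holds, $g$ has constant curvature. This curvature is nonzero because $\mathcal R_p(g_0)>0$. It has the same sign as that of $g_0$, since the sign is determined by whether $\pi_1M$ is finite.

In the positive case, the only even-dimensional space forms are the round $S^n$ and $\mathbb{RP}^n$, so $g$ and $g_0$ are homothetic. In the negative case they are homothetic by Mostow rigidity: closed hyperbolic manifolds of dimension at least three with isomorphic fundamental groups are isometric. Since the volumes agree, $g$ and $g_0$ are isometric. ∎

## 5. Sharpness and the product cases

**The exponent.** For $p<n/2$, the infimum of $\mathcal R_p$ over unit-volume metrics is zero. This is an observation of Gromov, recorded in [M1, §1]. So the range of $p$ in Theorem B is optimal.

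**The parity.** On an odd-dimensional sphere, shrinking the Hopf fibres makes the volume tend to zero with bounded curvature. The scale-invariant quantity $\operatorname{Vol}^{2p/n-1}\mathcal R_p$ then tends to zero for every $p>0$.

Together with Theorem B and the classical case $n=4$, these facts settle the question for all spheres.

**Corollary 5.** *Let $n\ge3$ and $p>0$. The round metric globally minimizes $\mathcal R_p$ on $S^n$ at fixed volume if and only if $n$ is even and $p\ge n/2$.*

**Products.** Theorem B does not extend to products of spheres. In fact, part (iii) of the main theorem of the source, which asserts stability for all $p\in[2,n]$, needs a correction.

**Proposition 6.** *Let $m\ge3$. The product of unit spheres $S^m\times S^m$ is unstable for $\mathcal R_p$ at fixed volume whenever*
$$0<p<2m-3-\frac1{m-1}.$$

**Proof.** A bar denotes the average over the first factor. Let $f$ be a first spherical harmonic on that factor, with $\overline{f^2}=1$. Then
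$$\bar f=0,\qquad\overline{|\nabla f|^2}=\overline{|\nabla^2f|^2}=m.$$
Put $g_t=g_1+e^{2u}g_2$ with $u=tf+a(t)$, where the constant $a(t)$ is chosen so that $\overline{e^{mu}}=1$. The volume is then fixed, and
$$a(t)=-\tfrac m2t^2+O(t^3),\qquad\overline{ue^{mu}}=\tfrac m2t^2+O(t^3).$$
The warped product curvature formulas give
$$F:=\frac{|\mathrm{Rm}_{g_t}|^2}{|\mathrm{Rm}_{g_0}|^2}=\frac12+\frac12\big(e^{-2u}-|\nabla u|^2\big)^2+\frac{|\nabla^2u+du\otimes du|^2}{m-1}.$$
Hence
$$F^{p/2}=1+\frac p2\Big(-2u+(p+2)u^2-|\nabla u|^2+\frac{|\nabla^2u|^2}{m-1}\Big)+O(t^3).$$
Averaging against $e^{mu}$ gives
$$\frac{\mathcal R_p(g_t)}{\mathcal R_p(g_0)}=1+\frac p2\Big(p-2m+3+\frac1{m-1}\Big)t^2+O(t^3).$$
The coefficient of $t^2$ is negative in the stated range. ∎

For example, $S^3\times S^3$ is unstable for $p=2$, and $S^4\times S^4$ is unstable for $p=n/2=4$. The proofs of Theorems A and B use no result of [M1].

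Global minimality for hyperbolic manifolds of odd dimension $n\ge5$, and for products of hyperbolic manifolds, is not decided here.
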